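\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\epsilon}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\p}{\partial}
\newcommand{\ls}{\lesssim}

\begin{document}

\title{Local regularity and blow-up for modified SQG patches\\ on the half-plane for all $\alpha<\frac12$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider modified SQG patches on the half-plane that may touch its boundary, with $\alpha=0$ being the Euler case and $\alpha=\frac12$ the SQG case. Local well-posedness and finite time blow-up were known for $\alpha\le\frac16$. We prove both for every $\alpha\in(0,\frac12)$, for patches whose curvature is square integrable against a negative power of the distance to the boundary. When $\alpha<\frac14$, this class contains all $H^3$ initial data. We also find the exact range of the $H^3$ theorem of Kiselev, Yao, and Zlato\v s, which they proved for $\alpha<\frac1{24}$. It holds for $\alpha<\frac18$ and fails for every $\alpha\in[\frac18,\frac12)$.
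\end{abstract}

\section{Introduction}

The modified SQG equations are the transport equations
\begin{equation}\label{sqg}
\p_t\omega+u\cdot\nabla\omega=0
\end{equation}
in which $u$ is a constant multiple of $\nabla^\perp(-\Delta)^{-1+\alpha}\omega$ and $\alpha\in(0,\frac12)$. They connect the 2D Euler equation ($\alpha=0$) to the surface quasi-geostrophic equation ($\alpha=\frac12$) of \cite{CMT}. A patch solution is a linear combination of characteristic functions of moving domains, and the basic question is whether their boundaries stay regular.

For Euler patches they do so forever, by the theorem of Chemin \cite{Ch} (see also Bertozzi and Constantin \cite{BeCo}). For $\alpha>0$, the local theory on the plane began with Rodrigo \cite{Ro} and Gancedo \cite{G}, and it now covers $H^2$ boundaries, by work of Gancedo and Patel \cite{GP} and of Chen and Sun \cite{CS}. Kiselev and Luo \cite{KL} showed ill-posedness in H\"older spaces and in Sobolev spaces not based on $L^2$. Singularities on the plane were observed numerically in \cite{CFMR}. G\'omez-Serrano and Pasquariello \cite{GSP} recently constructed them for unbounded fronts in the more singular regime $\alpha\in(\frac78,1)$.

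On the half-plane, a patch that touches the boundary also touches its own image, and this has confined the theory to small $\alpha$. Kiselev, Yao, and Zlato\v s \cite{KYZ} proved local well-posedness of $H^3$ patches for $\alpha<\frac1{24}$, and remarked that it might extend to $\alpha<\frac14$. With Ryzhik \cite{KRYZ} they obtained finite time blow-up for $\alpha<\frac1{24}$. Gancedo and Patel \cite{GP} proved both results for $H^2$ patches and $\alpha<\frac16$ (see \cite{MTXX} for more general kernels). Jeon and Zlato\v s \cite{JZ} reached $\alpha=\frac16$, within a theory of touching patches on the plane, and explained why $H^2$ regularity should not persist for larger $\alpha$. Zlato\v s \cite{Z} proved well-posedness and blow-up for locally Lipschitz solutions when $\alpha\le\frac14$. His blow-up argument, which stops working at $\alpha\approx0.257$, also applies to patches. For $\alpha>\frac16$, however, there was no local theory to combine it with.

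In this paper we treat all $\alpha\in(0,\frac12)$. Let $D:=\R\times\R^+$, $v^\perp:=(v_2,-v_1)$, and $\bar v:=(v_1,-v_2)$. The Biot--Savart law is
\begin{equation}\label{BS}
u(x,t):=\int_D\left(\frac{(x-y)^\perp}{|x-y|^{2+2\alpha}}-\frac{(x-\bar y)^\perp}{|x-\bar y|^{2+2\alpha}}\right)\omega(y,t)\,dy .
\end{equation}
We fix $\theta_1,\dots,\theta_N\in\R\setminus\{0\}$.

\begin{definition}
A \emph{configuration} is a family $\Omega=(\Omega_1,\dots,\Omega_N)$ of bounded open subsets of $D$ whose boundaries are pairwise disjoint simple closed $H^2$ curves. We write $\p\Omega:=\bigcup_k\p\Omega_k$, and denote arc-length by $s$ and curvature by $\kappa$.

Let $F(\Omega)$ be the least $F\ge2$ such that $|x|\le F$ on $\p\Omega$, each $\p\Omega_k$ has length in $[F^{-1},F]$, distinct boundaries are at distance at least $F^{-1}$, and the distance along $\p\Omega_k$ of any $x,y\in\p\Omega_k$ is at most $F|x-y|$. For $\beta\ge0$ let
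\[
E_\beta(\Omega):=\int_{\p\Omega\cap D}\frac{\kappa^2}{x_2^{\beta}}\,ds,\qquad
A_\beta(\Omega):=F(\Omega)+E_\beta(\Omega),\qquad
B(\Omega):=F(\Omega)+\int_{\p\Omega}(\kappa^2+\kappa_s^2)\,ds .
\]
\end{definition}

Note that $\kappa=0$ almost everywhere on $\p\Omega\cap\p D$. Our notion of solution is that of \cite{KYZ}. Below, $d_H$ is the Hausdorff distance.

\begin{definition}
Let $\Omega(t)$, $t\in[0,T)$, be configurations such that each $\p\Omega_k(t)$ is $d_H$-continuous in $t$. Let $\omega(\cdot,t):=\sum_k\theta_k\chi_{\Omega_k(t)}$ and let $u$ be given by \eqref{BS}. Then $\omega$ is a \emph{patch solution} if for all $t\in(0,T)$,
\begin{equation}\label{patch}
d_H\Big(\p\Omega(t+\tau),\ \{x+\tau u(x,t):x\in\p\Omega(t)\}\Big)=o(|\tau|)\qquad\text{as }\tau\to0 .
\end{equation}
It is an $H^2_\beta$ \emph{patch solution} if $A_\beta(\Omega(t))$ is bounded on compact subsets of $[0,T)$, and an $H^3$ \emph{patch solution} if $B(\Omega(t))$ is.
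\end{definition}

These $H^3$ patch solutions are the same as those in \cite{KYZ}, by Remark 2 after Definition 4.6 there. Our main result is the following.

\begin{theorem}\label{T1}
Let $\alpha\in(0,\frac12)$ and $\max\{0,6\alpha-1\}\le\beta<2$. For each configuration $\Omega(0)$ with $E_\beta(\Omega(0))<\infty$ there is a unique local $H^2_\beta$ patch solution starting from $\Omega(0)$. Its maximal time of existence $T_\omega$ is bounded below in terms of $\alpha$, $\beta$, the $\theta_k$, and an upper bound on $A_\beta(\Omega(0))$. If $T_\omega<\infty$, then $A_\beta(\Omega(t))\to\infty$ as $t\nearrow T_\omega$.
\end{theorem}

{\it Remarks.} 1. The choice $\beta=0$ is allowed exactly when $\alpha\le\frac16$, and gives the $H^2$ theory on the half-plane from \cite{GP,JZ}.

2. Lemma \ref{embed} shows that $E_\beta$ is finite for every $H^3$ configuration when $\beta<\frac12$. Hence for $\alpha<\frac14$ the theorem applies to \emph{all} the initial data considered in \cite{KYZ}.

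3. A contact of the form $x_2=|x_1|^p$ has finite $E_\beta$ when $p>\frac3{2-\beta}$. For $\beta=6\alpha-1$ this reads $p>\frac1{1-2\alpha}$. The heuristic in \cite{JZ} predicts instant loss of $H^2$ regularity for $p<\frac1{1-2\alpha}$, so we expect the lower bound on $\beta$ to be optimal, but we do not prove this. For $\alpha\ge\frac14$, quadratic tangencies are not covered.

4. The velocity is bounded and the areas $|\Omega_k(t)|$ are conserved. Also, $|\p\Omega_k|\le\sup_{\Omega_k}|x|^2\int\kappa^2ds$. So if $T_\omega<\infty$, then $E_\beta$, or an arc-chord ratio, or the reciprocal of the distance between two boundaries becomes unbounded.

\medskip
For $\alpha\ge\frac18$ it is necessary to leave the class $H^3$, even for analytic initial data.

\begin{theorem}\label{T2}
(a) Let $\alpha\in(0,\frac18)$. For each configuration $\Omega(0)$ with $H^3$ boundaries there is a unique local $H^3$ patch solution starting from $\Omega(0)$. If its maximal time $T_\omega$ is finite, then $B(\Omega(t))\to\infty$ as $t\nearrow T_\omega$.

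(b) Let $\alpha\in[\frac18,\frac12)$, $N=1$, $\theta_1=1$, and let $\Omega_1(0)$ be the unit disk centered at $(0,1)$. Then no $H^3$ patch solution with this initial value exists on any interval $[0,T)$.
\end{theorem}

Part (a) is \cite[Theorem 1.4]{KYZ} with $\frac18$ in place of $\frac1{24}$, the continuation criterion being in the form of Corollary 4.7(c) there. Our last result shows that singularities form in the whole range of Theorem \ref{T1}.

\begin{theorem}\label{T3}
Let $\alpha\in(0,\frac12)$, $N=2$, and $\theta_1=-\theta_2=1$. There is a configuration $\Omega(0)$ with $C^\infty$ boundaries and with $E_\beta(\Omega(0))<\infty$ for all $\beta<2$, such that $T_\omega<\infty$ in Theorem \ref{T1} for every admissible $\beta$.
\end{theorem}

{\it Remark.} This singularity is not an artifact of the weight. Proposition \ref{wedge} uses no boundary regularity, and it shows that the two patches collide in finite time along any odd continuation by transported sets. We do not determine which part of $A_\beta$ diverges first.

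\medskip
Let us describe the proofs and what they borrow. As in \cite{JZ}, we regularize the kernel and estimate the curvature directly (see also \cite{KL}). We use the symmetrization of the top order term from \cite{G} and the quadratic cancellation \eqref{P} for arc-length parametrizations (compare \cite{GP,CS}). The new ingredients are the weight, which forces the slope of $\p\Omega$ to be $O(x_2^{2\alpha})$, and the estimates that propagate it. These keep each patch together with its image, so that the vanishing of the Green's function on $\p D$ compensates for the weight.

Uniqueness follows by comparing a solution with regularized ones restarted along it. This is a variant of the telescoping argument in \cite{KYZ} and of Bressan's argument for conservation laws \cite{Br}.

For Theorem \ref{T3} we take the odd initial data and the moving trapezoid from \cite{KRYZ}. The arguments in \cite{KRYZ,GP,Z} bound the velocity by its worst case over all patches containing the trapezoid, and this is what limits $\alpha$. We show instead that the complement of the patch keeps a small density at all relevant scales. The tool is a localized form of the moment monotonicity that Iftimie, Sideris, and Gamblin \cite{ISG} found for the Euler equation.

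Section \ref{S2} contains the a priori estimates and Section \ref{S3} some geometric lemmas. Theorems \ref{T1} and \ref{T2}(a) are proved in Section \ref{S4}, Theorem \ref{T2}(b) in Section \ref{S5}, and Theorem \ref{T3} in Section \ref{S6}.

\section{A priori estimates for a regularized equation}\label{S2}

We let $a:=2\alpha\in(0,1)$ throughout. With $\beta$ as in Theorem \ref{T1}, we also let
\begin{equation}\label{par}
\mu:=\frac\beta2,\qquad b:=\frac{1+\beta}3,\qquad\text{so that}\qquad 0\le\mu<b<1,\qquad b\ge\max\{a,\tfrac13\}.
\end{equation}
Curves are oriented counter-clockwise, with unit tangent $\bt=(\bt_1,\bt_2)$ and inner unit normal $\bn=(-\bt_2,\bt_1)$. Thus $\p_s\bt=\kappa\bn$.

\subsection{The regularized equation}

For $\eps\in[0,1]$ let $f(p):=\frac1a(p+\eps^2)^{-a/2}$, $K_\eps(x):=f(|x|^2)$, and $G_\eps(x,y):=K_\eps(x-y)-K_\eps(x-\bar y)$. With $\nabla^\perp:=(\p_{x_2},-\p_{x_1})$, a configuration generates the velocity
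\begin{equation}\label{ueps}
\begin{split}
u^\eps(x)&:=-\nabla^\perp\int_DG_\eps(x,y)\omega(y)\,dy\\
&\phantom{:}=-\sum_j\theta_j\int_{\p\Omega_j}\big[K_\eps(x-y)\bt(y)+K_\eps(x-\bar y)\bar\bt(y)\big]\,ds(y),
\end{split}
\end{equation}
and $u^0$ is \eqref{BS}. We have $|\nabla K_\eps(x)|\le|x|^{-1-a}$, and comparison with a disk gives
\begin{equation}\label{rearr}
\int_E|x-y|^{-1-a}dy\le C(a)|E|^{(1-a)/2}
\end{equation}
for measurable $E$. So $u^\eps$ is bounded in terms of the areas of the patches, uniformly in $\eps$. Since $\nabla(K_1-K_0)\in L^1(\R^2)$, scaling yields
\begin{equation}\label{cons}
\|u^\eps-u^0\|_{L^\infty}\le C(a)\|\omega\|_{L^\infty}\,\eps^{1-a}.
\end{equation}

For $\eps>0$, the system $\p_tz_k(\xi,t)=u^\eps(z_k(\xi,t),t)$ for parametrizations of the boundaries is an ODE with a smooth right-hand side in $C^n(\T;\R^2)^N$, for each $n\ge1$. The curves move with a smooth divergence free field tangent to $\p D$. They therefore remain simple and disjoint, stay in $\bar D$, and enclose constant areas. All derivatives of $u^\eps$ are then bounded, so the solution is global, and it depends smoothly on its initial value. We write $S^\eps_t\Omega$ for the resulting evolution of $\Omega$.

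We call a configuration \emph{detached} if its boundaries are $C^\infty$ and do not meet $\p D$. This property is preserved by $S_t^\eps$.

Except in Lemma \ref{embed}, the rest of this section concerns $\eps\in(0,1]$ and a detached configuration with $A_\beta(\Omega)\le A$. We write $u$ for $u^\eps$. Constants in $\ls$ and $O(\cdot)$ depend only on $\alpha,\beta,A$, and the $\theta_k$. We fix one boundary $\Gamma=\p\Omega_k$, with arc-length parametrization $z(s)$ and height $h(s):=z(s)\cdot e_2>0$. Then
\[
h'=\bt_2,\qquad h''=\kappa\bt_1,\qquad \bt_1'=-\kappa h'.
\]
Let $g:=\kappa h^{-\mu}$, and let $m(s)$ be the supremum of the averages of $|g|$ over closed arcs containing $s$. Then $|g|\le m$, and the Hardy--Littlewood inequality gives $\|m\|_{L^2}\ls\|g\|_{L^2}\ls1$. Also $\|\kappa\|_{L^2}\ls1$.

\subsection{Lemmas on the height function}

The first lemma is a weighted version of \cite[Lemma 2.2]{KYZ}.

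\begin{lemma}\label{slope}
We have $|h'|^2\le4h^{1+\mu}m$ and $|h'|\ls h^b$.
\end{lemma}

\begin{proof}
After possibly reversing $s$, we can assume that $p:=h'(s)>0$. Let $l>0$ be the least number with $h'(s-l)=\frac p2$. On $[s-l,s]$ we have $h'\ge\frac p2$ and $0<h\le h(s)$, so $l\le2h(s)/p$. Moreover,
\[
\frac p2\le\int_{s-l}^s|\kappa|\le h(s)^\mu\int_{s-l}^s|g|\le h(s)^\mu\min\big\{l\,m(s),\ l^{1/2}\|g\|_{L^2}\big\}.
\]
Inserting the bound on $l$ gives both claims.
\end{proof}

The second lemma extends the range $\beta\le\frac16$ of the second inequality in \cite[Lemma 2.3]{KYZ}. The computation is of a kind familiar from entropy estimates for thin films \cite{BBD,BP}.

\begin{lemma}\label{embed}
If $\beta\in[0,\frac12)$ and $\Omega$ is any configuration with $B(\Omega)\le A$, then $E_\beta(\Omega)\le C(\beta,A)$.
\end{lemma}

\begin{proof}
On one boundary curve let $\varphi:=h+\delta$ with $\delta\in(0,1)$, and let
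\[
I_1:=\int(\varphi'')^2\varphi^{-\beta},\qquad I_2:=\int(\varphi')^2\varphi''\varphi^{-1-\beta},\qquad I_3:=\int(\varphi')^4\varphi^{-2-\beta}.
\]
Integration by parts gives $I_2=\frac{1+\beta}3I_3$ and $I_1=\beta I_2-\int\varphi'\varphi'''\varphi^{-\beta}$. Since $I_2^2\le I_1I_3$, we get $I_2\le\frac3{1+\beta}I_1$, and so
\[
\frac{1-2\beta}{1+\beta}\,I_1\le\|\varphi'''\|_{L^1}\|\varphi'\varphi^{-\beta}\|_{L^\infty}.
\]
From $h\ge0$ and Taylor's formula we have $(h')^2\le2\|h''\|_{L^\infty}h$, so the right-hand side is bounded uniformly in $\delta$. Finally, $\kappa^2=(h'')^2+\kappa^2(h')^2\le(h'')^2+C(A)h$, and we let $\delta\to0$.
\end{proof}

\subsection{Estimates on the kernels}\label{kern}

Consider two points $s\ne\sigma$ of $\Gamma$. Functions without a tilde are evaluated at $s$, and those with a tilde at $\sigma$. Let $I$ be the shorter arc joining the points, and let
\[
\rho:=|I|,\qquad H:=\max_Ih,\qquad r:=|z(s)-\bar z(\sigma)|,\qquad\Theta:=\int_I|\kappa|,\qquad M:=m+\tilde m .
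\]
Since $r\ge h+\tilde h$, $r\ge|z-\tilde z|\ge\rho/A$, and $H\le h+\rho$, we have
\begin{equation}\label{basic}
\rho+H\ls r\ls1,\qquad \Theta\ls H^\mu\rho^{1/2}\ls\rho^{1/2},\qquad\Theta\le H^\mu\rho\,m .
\end{equation}
Also $|\bn\cdot\tilde\bt|=|\bt\cdot\tilde\bn|\le\Theta$. The errors in the weighted estimate will be dominated by the kernel
\[
W(s,\sigma):=\rho^{-a}+\rho^{-1+a/2}+H^br^{-1}\rho^{-a}.
\]
We will often use that $H^br^{-1-a}\ls W$.

\begin{lemma}\label{schur}
We have $\int_\Gamma W\,d\sigma\ls1$. Since $W$ is symmetric, the integral operator with kernel $W$ has norm $O(1)$ on $L^2(\Gamma)$.
\end{lemma}

\begin{proof}
Lemma \ref{slope} gives $H-h\ls H^{1/3}\rho$, so $H\ls h+\rho^{3/2}$. Since $b\ge a$, it follows that
\[
H^br^{-1}\rho^{-a}\ls h^a(h+\rho)^{-1}\rho^{-a}+\rho^{-1+a/2}.
\]
The integral of the first term over $\rho\in(0,\infty)$ is finite and independent of $h$. The last claim is Schur's test.
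\end{proof}

Let $P:=|z-\tilde z|^2$ and $Q:=4h\tilde h$, so that $r^2=P+Q$. The kernels we need are
\[
G:=G_\eps(z,\tilde z)=f(P)-f(P+Q)\qquad\text{and}\qquad\bar K:=f(P+Q),
\]
and both are symmetric in $(s,\sigma)$. Let $\p_+:=\p_s+\p_\sigma$.

\begin{lemma}\label{kernels}
We have
\begin{gather}
|G|\ls hr^{-1}\rho^{-a},\qquad|\p_+G|\ls(h/H)^\mu\,W,\qquad|\p_+\bar K|\ls W,\label{k1}\\
|\tilde h^\mu-h^\mu|\,|\p_\sigma G|\ls h^\mu W,\label{k2}\\
\Theta\,|\p_+^2G|+h^b|\p_+^2\bar K|\ls h^\mu WM.\label{k3}
\end{gather}
\end{lemma}

\begin{proof}
We have $|f^{(j)}(p)|\ls p^{-j-a/2}$ for $j\le3$, uniformly in $\eps$. Hence the differences $\Delta_j:=f^{(j)}(P)-f^{(j)}(r^2)$ satisfy
\begin{equation}\label{Delta}
|\Delta_j|\ls P^{-j-a/2}\min\{1,Q/P\}\ls hHr^{-2}\rho^{-2j-a}\qquad(j=0,1,2).
\end{equation}
Next,
\[
\p_+P=2(z-\tilde z)\cdot(\bt-\tilde\bt),\qquad\p_+^2P=2|\bt-\tilde\bt|^2+2(z-\tilde z)\cdot(\kappa\bn-\tilde\kappa\tilde\bn).
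\]
Write $z-\tilde z=\pm\int_I\bt(s')ds'$ and use $2\bt(s')\cdot(\bt-\tilde\bt)=|\bt(s')-\tilde\bt|^2-|\bt(s')-\bt|^2$. This gives
\begin{equation}\label{P}
|\p_+P|\le\rho\Theta^2\ls\rho^2 .
\end{equation}
The same representation gives $|\p_+^2P|\le2\Theta^2+2\rho\Theta(|\kappa|+|\tilde\kappa|)$. With \eqref{basic} we obtain
\begin{equation}\label{P2}
\rho^{-2}(\p_+P)^2+|\p_+^2P|\ls\rho\,\Theta H^\mu M .
\end{equation}
For $Q$, Lemma \ref{slope} and $|h''|\le h^\mu m$ yield
\begin{equation}\label{Q}
\begin{split}
|\p_+Q|&\ls h^b\tilde h+h\tilde h^b\ls h^bH\le(h/H)^\mu H^{1+b},\\
(\p_+Q)^2&\ls(h^{1+\mu}\tilde h^2+h^2\tilde h^{1+\mu})M\ls h^{2\mu}r^{3-\mu}M,\\
|\p_+^2Q|&\ls\big(h^\mu\tilde h+(h\tilde h)^{(1+\mu)/2}+h\tilde h^\mu\big)M\ls h^\mu rM .
\end{split}
\end{equation}

Now \eqref{k1} follows from \eqref{Delta}, \eqref{P}, \eqref{Q}, $hHr^{-2}\ls(h/H)^\mu$, and
\[
G=\Delta_0,\qquad\p_+G=\Delta_1\p_+P-f'(r^2)\p_+Q,\qquad\p_+\bar K=f'(r^2)(\p_+P+\p_+Q).
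\]
Similarly, $|\p_\sigma P|\le2\rho$ and $|\p_\sigma Q|\le4h$ give $|\p_\sigma G|\ls hr^{-1}\rho^{-1-a}$. Since
\[
|\tilde h^\mu-h^\mu|\le h^{\mu-1}|\tilde h-h|\ls h^{\mu-1}H^b\rho,
\]
we get \eqref{k2}. Finally,
\[
\p_+^2G=\Delta_2(\p_+P)^2+\Delta_1\p_+^2P-R,\qquad\p_+^2\bar K=f''(r^2)(\p_+P)^2+f'(r^2)\p_+^2P+R,
\]
where
\[
R:=f''(r^2)\big(2\,\p_+P\,\p_+Q+(\p_+Q)^2\big)+f'(r^2)\p_+^2Q .
\]
By \eqref{P2} we have $(\p_+P)^2\ls r^{3+\mu}M$, so \eqref{Q} gives $|R|\ls h^\mu r^{-1-a}M$. Using $\Theta^2\ls\rho$ and $\Theta\ls r^{\mu+1/2}=r^{3b/2}\ls r^{3a/2}$, we conclude that
\begin{align*}
\Theta|\p_+^2G|&\ls\big(hH^{1+\mu}r^{-2}\rho^{-a}+h^\mu r^{-1+a/2}\big)M\ls h^\mu WM,\\
h^b|\p_+^2\bar K|&\ls h^bH^\mu r^{-1-a}M\le h^\mu H^br^{-1-a}M\ls h^\mu WM.\qedhere
\end{align*}
\end{proof}

\subsection{Energy estimates}

Let $\lambda:=\bt\cdot\p_su$. When $\Gamma$ moves with velocity $u$, its tangent rotates at the rate $\bn\cdot\p_su$. Hence along trajectories,
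\begin{equation}\label{geom}
\p_t(ds)=\lambda\,ds,\qquad\p_t\p_s=\p_s\p_t-\lambda\p_s,\qquad\p_t\kappa=\bn\cdot\p_s^2u-2\lambda\kappa .
\end{equation}
Time derivatives below are taken along $S^\eps_t$.

\subsubsection*{The evolution of $E_\beta$}

\begin{proposition}\label{main}
We have $|\lambda|\ls1$ and $|u_2|\ls h$ on $\Gamma$, as well as $|\frac d{dt}E_\beta|\ls1$.
\end{proposition}

\begin{proof}
By \eqref{geom},
\[
\frac d{dt}\int_\Gamma\kappa^2h^{-\beta}ds=-\int_\Gamma\Big(3\lambda+\beta\frac{u_2}h\Big)g^2ds+2\int_\Gamma g\,h^{-\mu}\,\bn\cdot\p_s^2u\,ds .
\]
So we must bound $\lambda$, $u_2/h$, and the last integral. All three are linear in $u$.

\smallskip\noindent\textbf{Step 1: the other patches.} Let $V$ be the part of \eqref{ueps} with $j\ne k$. Its derivatives of order at most 3 are $O(1)$ within distance $\frac1{2A}$ of $\Gamma$, and $V_2=0$ on $\p D$. Thus $|\p_sV|\ls1$ and $|V_2|+|\p_{x_1}^2V_2|\ls h$ on $\Gamma$. Since $\bt=(\bt_1,h')$ and $\bn=(-h',\bt_1)$, we get
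\[
\bn\cdot\p_s^2V=\bt_1^3\,\p_{x_1}^2V_2+O(|h'|+|\kappa|)=O\big(h^\mu(1+|g|)\big),
\]
which suffices.

\smallskip\noindent\textbf{Step 2: the patch itself and its image.} Their contribution to $u$ on $\Gamma$ is $-\theta_kv$, where
\[
v(s):=\int_\Gamma\big[G\,\tilde\bt+2\bar K\,\tilde\bt_1e_1\big]d\sigma .
\]
By \eqref{k1} and Lemmas \ref{slope} and \ref{schur}, $|v_2|\le\int|G||\tilde h'|d\sigma\ls h\int W d\sigma\ls h$. By periodicity, we may differentiate $v$ by applying $\p_+$ to the integrand. Hence
\[
|\bt\cdot\p_sv|\ls\int_\Gamma\Big[|\p_+G|+|\p_+\bar K|+\big(|G|\Theta+\bar K|\tilde h'|\big)|\tilde\kappa|\Big]d\sigma\ls1+\int_\Gamma(\rho^{1/2-a}+1)|\tilde\kappa|\,d\sigma\ls1,
\]
where we used $\bar K|\tilde h'|\ls r^{b-a}\ls1$ and $\rho^{1/2-a}\in L^2$.

Differentiate twice, and integrate by parts in $\sigma$ where both derivatives fall on $\tilde\bt$. We get
\begin{align*}
\bn\cdot\p_s^2v={}&\int_\Gamma\Big[\p_+^2G\;\bn\cdot\tilde\bt+(2\p_+G-\p_\sigma G)\,\tilde\kappa\;\bn\cdot\tilde\bn\Big]d\sigma\\
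&-2h'\int_\Gamma\Big[\p_+^2\bar K\;\tilde\bt_1-(2\p_+\bar K-\p_\sigma\bar K)\,\tilde\kappa\,\tilde h'\Big]d\sigma .
\end{align*}
The terms with $\p_+^2$ are $O(h^\mu WM)$ by \eqref{k3}. So is the term with $\p_+G$, by \eqref{k1} and $|\tilde\kappa|\le H^\mu M$. So is the last term, because
\[
|h'|\,|2\p_+\bar K-\p_\sigma\bar K|\,|\tilde\kappa\tilde h'|\ls h^br^{-1-a}H^\mu M\le h^\mu H^br^{-1-a}M .
\]
In the term with $\p_\sigma G$ we write $\tilde\kappa=h^\mu\tilde g+(\tilde h^\mu-h^\mu)\tilde g$ and use \eqref{k2}. Altogether,
\[
h^{-\mu}\,\bn\cdot\p_s^2v=-\int_\Gamma\p_\sigma G\;(\bn\cdot\tilde\bn)\,\tilde g\,d\sigma+O\Big(\int_\Gamma WM\,d\sigma\Big).
\]
The error is $O(1)$ in $L^2(\Gamma)$ by Lemma \ref{schur}. For the main term, exchanging $s$ and $\sigma$ gives
\[
\iint\p_\sigma G\;(\bn\cdot\tilde\bn)\,g\tilde g\,d\sigma ds=\frac12\iint\p_+G\;(\bn\cdot\tilde\bn)\,g\tilde g\,d\sigma ds,
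\]
which is $O(1)$ by \eqref{k1} and Lemma \ref{schur}.
\end{proof}

\subsubsection*{The evolution of normal variations}

\begin{proposition}\label{lin}
Let $z^\vartheta(\xi,t)$ be a smooth one-parameter family of detached solutions of the regularized equation, and let $\phi:=\bn\cdot\p_\vartheta z^\vartheta$. At any $(\vartheta,t)$ where $A_\beta\le A$, we have
\[
\frac d{dt}\int_{\p\Omega}\phi^2ds\ls\int_{\p\Omega}\phi^2ds .
\]
\end{proposition}

\begin{proof}
We have $\phi|\p_\xi z|=\det(\p_\xi z,\p_\vartheta z)$, as well as $\p_t\p_\xi z=(\nabla u)\p_\xi z$ and $\p_t\p_\vartheta z=(\nabla u)\p_\vartheta z+\p_\vartheta u$. Since $\nabla u$ has trace zero, it follows that $\p_t\phi+\lambda\phi=\bn\cdot\p_\vartheta u$. The first formula in \eqref{ueps} and $\bn\cdot\nabla^\perp=-\p_s$ give
\[
\bn\cdot\p_\vartheta u=-\sum_j\theta_j\int_{\p\Omega_j}\p_sG_\eps(z(s),y)\,\phi(y)\,ds(y).
\]
For $j\ne k$ the kernel is $O(1)$. Symmetrizing the term $j=k$, we find
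\[
\frac d{dt}\int_\Gamma\phi^2ds=-\int_\Gamma\lambda\phi^2ds-\theta_k\iint\p_+G\;\phi\tilde\phi\,d\sigma ds+O\big(\|\phi\|_{L^2(\p\Omega)}^2\big).
\]
Now use Proposition \ref{main}, \eqref{k1}, and Lemma \ref{schur}, and sum in $k$.
\end{proof}

\subsubsection*{The evolution of the $H^3$ norm}

\begin{proposition}\label{H3}
If $\alpha<\frac18$ and $B(\Omega)\le A$, then $|\lambda|\ls1$ and $|\frac d{dt}\int_{\p\Omega}(\kappa^2+\kappa_s^2)ds|\ls1$.
\end{proposition}

\begin{proof}
Since $a<\frac14$, we can fix $\beta\in(2a,\frac12)$. Then $\mu>a$, and $A_\beta(\Omega)\ls1$ by Lemma \ref{embed}, so $\|m\|_{L^2}\ls1$. Also, $z''$ is bounded in $C^{1/2}$. From \eqref{geom},
\[
\p_t\kappa_s=\bn\cdot\p_s^3u-3\kappa\,\bt\cdot\p_s^2u-2\kappa^2\,\bn\cdot\p_su-3\lambda\kappa_s .
\]
It thus suffices to bound $\|\p_su\|_{L^\infty}$, $\|\p_s^2u\|_{L^2}$, and $\int\kappa_s\,\bn\cdot\p_s^3u\,ds$. This is immediate for the field $V$ above. The field $v$ is the sum over $\zeta\in\{z,\bar z\}$ of
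\[
v_\zeta(s):=\int_\Gamma K\,\zeta'(\sigma)\,d\sigma,\qquad\text{where } K:=K_\eps(w)\text{ and }w:=z(s)-\zeta(\sigma).
\]
We have $|w|\gtrsim\rho$, $|\p_+w|\ls\rho+|\tilde h'|$, and $|\p_+^2w|\ls\rho^{1/2}+|\tilde h''|$. The terms with $\tilde h$ are only needed when $\zeta=\bar z$, and then $\tilde h\le|w|$. So $(h')^2\ls h$, Lemma \ref{slope}, and $|h''|\le h^\mu m$ give
\[
|\p_+w|^2\ls|w|\qquad\text{and}\qquad|w|^{-1}|\p_+w|^2+|\p_+^2w|\ls|w|^\mu(1+\tilde m).
\]
Let $W_1:=\rho^{\mu-a-1}$, which is integrable, and $M_1:=1+\tilde m+|\kappa_s|+|\tilde\kappa_s|$. The chain rule yields
\begin{gather*}
|K|+|\p_+K|\ls\rho^{-1/2-a}\ls W_1,\\
|\p_+^2K|+|\p_+w||\p_+^3K|\ls\frac{|w|^{-1}|\p_+w|^2+|\p_+^2w|+|\p_+w||\p_+^3w|}{|w|^{1+a}}\ls W_1M_1 .
\end{gather*}
Hence $\p_sv_\zeta=O(1)$ and $\p_s^2v_\zeta=O(\int W_1M_1d\sigma)$, and the latter is $O(1)$ in $L^2$.

Let $\nu:=\bn$ if $\zeta=z$ and $\nu:=\bar\bn$ if $\zeta=\bar z$. Then $\zeta''''=(\kappa_s\nu)'+O(1+|\kappa_s|)$. Since also $|\bn\cdot\tilde\zeta'|=|\bn\cdot\p_+w|\le|\p_+w|$, we obtain
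\[
\bn\cdot\p_s^3v_\zeta=-\int_\Gamma\p_\sigma K\,(\bn\cdot\tilde\nu)\,\tilde\kappa_s\,d\sigma+O\Big(\int_\Gamma W_1M_1d\sigma\Big).
\]
Both $K$ and $\bn\cdot\tilde\nu$ are symmetric in $(s,\sigma)$. After integrating against $\kappa_s$ we may therefore replace $\p_\sigma K$ by $\frac12\p_+K=O(W_1)$, which finishes the proof.
\end{proof}

\section{Estimates on the geometry of $H^2$ patches}\label{S3}

For two configurations we let
\[
d(\Omega,\Omega'):=\max_kd_H(\p\Omega_k,\p\Omega_k'),\qquad|\Omega\triangle\Omega'|:=\sum_k|\Omega_k\triangle\Omega'_k| .
\]
Parametrizations are counter-clockwise maps on $\T$ with non-vanishing speed. A small $C^1$ perturbation of a parametrization changes all arcs and chords by factors close to 1. So the curves stay simple and disjoint, and $F$ is continuous under such perturbations.

\begin{lemma}\label{compact}
(a) Let $A_\beta(\Omega^n)\le A$ and let $z^n$ be constant speed parametrizations of $\p\Omega^n$. Along a subsequence, $z^n$ converges in $C^1$ to a constant speed parametrization of a configuration $\Omega$ with $A_\beta(\Omega)\le A$, and $d(\Omega^n,\Omega)+|\Omega^n\triangle\Omega|\to0$.

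(b) Let $z\in H^2$ parametrize a configuration with $A_\beta\le A$, and let $\varphi_{\delta'}$ be a standard mollifier. If $\delta>0$ is small and then $\delta'>0$ is small enough, $\varphi_{\delta'}*z+\delta e_2$ parametrizes a detached configuration with $A_\beta\le A+1$. The choices are uniform over $H^2$-compact sets of such $z$.

Both claims also hold with $B$ and $H^3$ in place of $A_\beta$ and $H^2$.
\end{lemma}

\begin{proof}
For $\delta>0$, the functional $\int\kappa^2(x_2+\delta)^{-\beta}ds$ is continuous for strong $H^2$ convergence and lower semicontinuous for weak $H^2$ convergence. It increases to $E_\beta$ as $\delta\searrow0$, because $\kappa=0$ almost everywhere on $\p\Omega\cap\p D$. This gives (b). It also gives (a), since $z^n$ is bounded in $H^2$, which embeds compactly in $C^1$, and the inequalities defining $F$ pass to the limit. The case of $B$ is the same, without the weight.
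\end{proof}

{\it Remark.} By (a), any $d$-continuous family $\Omega(t)$ with bounded $A_\beta$ is continuous in measure. Then \eqref{rearr} and \eqref{cons} show that its velocity \eqref{BS} is continuous in $(x,t)$.

\medskip
The next lemma is an $H^2$ version of \cite[Lemma 4.11]{KYZ}.

\begin{lemma}\label{path}
For each $A$ there are $d_0>0$ and $C$ with the following property. If $A_\beta(\Omega^0),A_\beta(\Omega^1)\le A$ and $d:=d(\Omega^0,\Omega^1)\le d_0$, then there are constant speed parametrizations $z^0,z^1$ of their boundaries with $\|z^0-z^1\|_{L^\infty}\le Cd$. Moreover, for each $\vartheta\in[0,1]$, the map $z^\vartheta:=(1-\vartheta)z^0+\vartheta z^1$ parametrizes a configuration with $A_\beta\le C$.
\end{lemma}

\begin{proof}
Choose the parametrizations so that $|z_k^0(0)-z_k^1(0)|\le d$ for each $k$. A constant speed parametrization is determined by the curve and the initial point. Lemma \ref{compact}(a) therefore shows that $\|z^0-z^1\|_{C^1}$ is as small as we wish once $d_0$ is small. In particular, the $z^\vartheta$ parametrize configurations with $F\ls1$ and with speeds comparable to 1.

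Fix $k$ and drop it from the notation. Let $w:=z^0-z^1$ and $e:=\|w\|_{L^\infty}$. For each $\xi$ there is $\xi'$ with $|z^0(\xi)-z^1(\xi')|\le d$, and the arc-chord bound gives $|\xi-\xi'|\ls d+e$. Since $z^1$ is bounded in $C^{1,1/2}$,
\begin{equation}\label{normal}
w(\xi)=(\xi'-\xi)\,\p_\xi z^1(\xi)+O(d+e^{3/2}).
\end{equation}
As $\p_\xi^2z^1\perp\p_\xi z^1$, we get $|w\cdot\p_\xi^2z^1|\ls(d+e^{3/2})|\p_\xi^2z^1|$, and the same holds for $z^0$. The periodic function $p:=w\cdot\p_\xi(z^0+z^1)$ satisfies $|p(0)|\ls d$ and
\[
p'=\big(|\p_\xi z^0|^2-|\p_\xi z^1|^2\big)+w\cdot\p_\xi^2(z^0+z^1).
\]
The second term is $O(d+e^{3/2})$ in $L^1$. The first is constant, so it obeys the same bound because $\int p'=0$. Thus $|p|\ls d+e^{3/2}$. Since $\p_\xi z^1\cdot\p_\xi(z^0+z^1)\gtrsim1$, \eqref{normal} now gives $e\ls d+e^{3/2}$. As $e$ is small, $e\ls d$.

Finally, let $h^\vartheta:=z^\vartheta\cdot e_2$. Then $h^\vartheta\ge\max\{(1-\vartheta)h^0,\vartheta h^1\}$, and $\p_\xi^2z^i=0$ almost everywhere on $\{h^i=0\}$. With the convention $0/0=0$, we have almost everywhere
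\[
\frac{|\p_\xi^2z^\vartheta|^2}{(h^\vartheta)^\beta}\le2(1-\vartheta)^{2-\beta}\frac{|\p_\xi^2z^0|^2}{(h^0)^\beta}+2\vartheta^{2-\beta}\frac{|\p_\xi^2z^1|^2}{(h^1)^\beta}.
\]
This bounds $E_\beta$ because $\beta<2$.
\end{proof}

\section{Local regularity for the patch equation}\label{S4}

All constants in this section are independent of $\eps\in(0,1]$.

\subsection{Uniform bounds for the regularized equation}

\begin{proposition}\label{unif}
For each $A\ge2$ there are $T>0$ and $C$ such that $A_\beta(\Omega)\le A$ implies $A_\beta(S_t^\eps\Omega)\le5A$ and $|\p_\xi z(\xi,t)|\le C|\p_\xi z(\xi,0)|$ for $t\in[0,T]$. If $\alpha<\frac18$, the same holds with $B$ in place of $A_\beta$.
\end{proposition}

\begin{proof}
First let $\Omega$ be detached, with $A_\beta(\Omega)\le A':=A+1$. As long as $A_\beta(S_t^\eps\Omega)\le3A'$, \eqref{rearr} and Proposition \ref{main} give $|u^\eps|+|\lambda|+|\frac d{dt}E_\beta|\le C$. So points move by at most $Ct$, and length elements change by factors in $[e^{-Ct},e^{Ct}]$.

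By \eqref{basic}, there is $\rho_0(A)>0$ such that arcs of length at most $\rho_0$ are at most twice as long as their chords. Two points whose distance along the curve at time $t$ is $\rho\ge\rho_0$ are at least $e^{-Ct}\rho/A'-2Ct$ apart. Hence for $t\le T(A)$ we have $F\le\frac32A'$ and $E_\beta\le A'+1$, and the sum of these bounds is less than $3A'$. By continuity, $A_\beta(S^\eps_t\Omega)\le3A'\le5A$ on $[0,T]$.

The general case follows from Lemma \ref{compact} and the continuous dependence of the regularized solution on its initial value in $C^1$. For $B$ we use Proposition \ref{H3} instead.
\end{proof}

\begin{proposition}\label{stab}
For each $A$ there are $T,d_0>0$ and $C$ such that if $A_\beta(\Omega^0),A_\beta(\Omega^1)\le A$ and $d(\Omega^0,\Omega^1)\le d_0$, then
\[
|S_t^\eps\Omega^0\,\triangle\,S_t^\eps\Omega^1|\le C\,d(\Omega^0,\Omega^1)\qquad\text{for }t\in[0,T].
\]
\end{proposition}

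\begin{proof}
Take $z^\vartheta$ from Lemma \ref{path}, and let $z^\vartheta(\cdot,t)$ be the regularized solution starting from $\varphi_{\delta'}*z^\vartheta+\delta e_2$, with $\delta,\delta'$ from Lemma \ref{compact}(b). By Proposition \ref{unif}, $A_\beta\ls1$ for all $(\vartheta,t)\in[0,1]\times[0,T]$, where $T$ depends only on $A$. At $t=0$ we have $|\p_\vartheta z^\vartheta|\ls d(\Omega^0,\Omega^1)$. Proposition \ref{lin} then gives $\|\phi\|_{L^2}\ls d(\Omega^0,\Omega^1)$ on $[0,1]\times[0,T]$.

A point that has different winding numbers with respect to $z_k^0(\cdot,t)$ and $z_k^1(\cdot,t)$ lies on $z_k^\vartheta(\cdot,t)$ for some $\vartheta$. By the area formula, such points form a set of measure at most
\[
\int_0^1\!\!\int_\T|\det(\p_\xi z_k^\vartheta,\p_\vartheta z_k^\vartheta)|\,d\xi\,d\vartheta=\int_0^1\!\!\int|\phi|\,ds\,d\vartheta\ls d(\Omega^0,\Omega^1).
\]
Now let $\delta'\to0$ and $\delta\to0$.
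\end{proof}

\subsection{Existence and uniqueness of patch solutions}

\begin{proof}[Proof of Theorem \ref{T1}]
\textbf{Existence.} Let $A_\beta(\Omega(0))\le A$ and let $T$ be from Proposition \ref{unif}. The regularized solutions $z^\eps$ with a fixed initial parametrization are uniformly Lipschitz on $\T\times[0,T]$. So they converge uniformly to some $z$ along a sequence $\eps\to0$. By Lemma \ref{compact}(a), the sets $z_k(\T,t)$ are the boundaries of a configuration $\Omega(t)$ with $A_\beta(\Omega(t))\le5A$, and $|S_t^\eps\Omega(0)\triangle\Omega(t)|\to0$.

Let $u$ be the velocity \eqref{BS} of $\Omega(t)$. By \eqref{rearr} and \eqref{cons}, $u^\eps(\cdot,t)\to u(\cdot,t)$ uniformly for each $t$. Hence
\[
z_k(\xi,t)=z_k(\xi,0)+\int_0^tu(z_k(\xi,t'),t')\,dt' .
\]
Since $u$ is continuous, this yields \eqref{patch}, including its one-sided versions at $0$ and $T$. Passing to the limit also shows that $|\Omega_k(t)|$ is constant and that
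\begin{equation}\label{weak}
\int_{\Omega_k(t)}\psi(x,t)\,dx-\int_{\Omega_k(0)}\psi(x,0)\,dx=\int_0^t\!\!\int_{\Omega_k(t')}(\p_t\psi+u\cdot\nabla\psi)\,dx\,dt'
\end{equation}
for all $\psi\in C^1_c(\R^2\times\R)$.

\smallskip\noindent\textbf{Uniqueness.} Let $\Omega(\cdot)$ be any patch solution with $A_\beta\le A$ on $[0,t]$. Assume that $t$ does not exceed the time from Proposition \ref{unif} for $A$, nor the time from Proposition \ref{stab} for $5A$. We claim that
\begin{equation}\label{rate}
|\Omega(t)\,\triangle\,S_t^\eps\Omega(0)|\ls t\,\eps^{1-a}.
\end{equation}
Let $\Xi(t'):=S^\eps_{t-t'}\Omega(t')$ for $t'\in[0,t]$. For small $\tau>0$, Propositions \ref{unif} and \ref{stab} give
\[
|\Xi(t'+\tau)\,\triangle\,\Xi(t')|\ls d\big(\Omega(t'+\tau),\,S_\tau^\eps\Omega(t')\big).
\]
The right-hand side tends to 0 with $\tau$, uniformly in $t'$, so $t'\mapsto|\Xi(t')\triangle\Xi(0)|$ is continuous. Since the boundaries are disjoint and continuous in time, \eqref{patch} holds for each of them separately. Together with \eqref{cons}, it shows that for each $t'\in(0,t)$ the right-hand side is at most $C\eps^{1-a}\tau+o(\tau)$. So the upper right Dini derivative of $|\Xi(t')\triangle\Xi(0)|$ is $O(\eps^{1-a})$ on $(0,t)$, and \eqref{rate} follows.

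Letting $\eps\to0$ in \eqref{rate}, we see that two solutions with the same initial value agree for a time that depends only on a common bound on $A_\beta$. By iteration, they agree as long as both exist.

Finally, solutions can be concatenated. If $T_\omega<\infty$ and $A_\beta(\Omega(t_n))$ were bounded for some $t_n\nearrow T_\omega$, then restarting at $t_n$ would extend the solution past $T_\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(a)]
Existence and the continuation criterion are proved as above, with $B$ in place of $A_\beta$. Uniqueness follows from Theorem \ref{T1} with $\beta=0$.
\end{proof}

\section{Proof of Theorem \ref{T2}(b)}\label{S5}

Assume that an $H^3$ patch solution exists. We will show that the thin gap under the disk obeys a conservation law with a non-smooth flux, and that this is incompatible with $H^3$ regularity. In this section, points of the plane are written as $(x,y)$.

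By Lemma \ref{compact}(a) and the compact embedding $H^3\subseteq C^2$, the curve $\p\Omega(t)$ varies continuously in $C^2$. So for $t\in[0,T]$ with $T$ small, $\p\Omega(t)\cap([-\frac12,\frac12]\times[0,1])$ is a graph $y=h(x,t)\in[0,\frac14]$. Here $h(\cdot,t)$ is bounded in $H^3$, is continuous in $t$ with values in $C^2$, and satisfies $\frac12\le h_{xx}\le2$. It has a unique minimum point $X(t)$, which is continuous in $t$, and we can assume that $|X(t)|\le\frac18$.

From \eqref{patch} we get $h(x+\tau u_1,t+\tau)=h(x,t)+\tau u_2+o(\tau)$, with $u$ evaluated at $(x,h(x,t))$. Hence $h_t=u_2-u_1h_x$, and $h$ is $C^1$ for $t\in(0,T)$. Since $u$ has a $C^1$ stream function that vanishes on $\p D$, this equation is
\begin{equation}\label{claw}
h_t+\Psi_x=0,\qquad\text{where}\quad\Psi(x,t):=\int_0^{h(x,t)}u_1(x,y,t)\,dy .
\end{equation}

\noindent\textbf{Step 1: the contact persists.} The function $h_*(t):=\min h(\cdot,t)$ satisfies $h_*'=u_2(X,h_*,t)$. We evaluate this by \eqref{ueps} with $\eps=0$, in the notation of Section \ref{kern}. The curvature is bounded and the tangent at $(X,h_*)$ is horizontal, so $|\tilde\bt_2|\ls\rho$. The bound \eqref{Delta}, which only uses the arc-chord condition, gives $|G|\ls h_*\rho^{-1-a}$. Thus $|h_*'|\ls h_*$, and so $h_*\equiv0$. In particular,
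\begin{equation}\label{parab}
\tfrac14(x-X(t))^2\le h(x,t)\le(x-X(t))^2 .
\end{equation}

\noindent\textbf{Step 2: the flux.} We claim that there are $c_1>0$ and a continuous function $V(x,t)$, bounded in $H^2(-\frac14,\frac14)$ uniformly in $t$, such that
\begin{equation}\label{flux}
\Psi=hV+(c_1+o(1))\,h^{2-a}\qquad\text{as $x-X(t)\to0$, uniformly in $t$.}
\end{equation}
We drop $t$ from the notation. By \eqref{ueps}, $u_1(x,y)=q(x,y)+q(x,-y)$, where
\[
q(x,y):=-\int_{\p\Omega}K_0((x,y)-z)\,\bt_1\,ds .
\]
So $\Psi(x)=\int_0^{2h(x)}q(x,h(x)-\delta)\,d\delta$. Let $\chi\in C_c^\infty(-\frac18,\frac18)$ equal 1 near 0, and let $p_\xi(x):=\int_0^1h_x(x+\vartheta\xi)\,d\vartheta$. For $|x|\le\frac14$ and $0\le\delta\le2h(x)$ we have
\[
q(x,h(x)-\delta)=-\frac1a\int_\R\frac{\chi(\xi)\,d\xi}{|(\xi,\ \xi p_\xi(x)+\delta)|^{a}}+q_0(x,h(x)-\delta).
\]
The function $q_0$ comes from the distant part of the curve, and it is smooth on $[-\frac14,\frac14]^2$ with bounds uniform in $t$. Let
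\[
V(x):=2q(x,h(x))=-\frac2a\int_\R\chi(\xi)|\xi|^{-a}\big(1+p_\xi(x)^2\big)^{-a/2}d\xi+2q_0(x,h(x)).
\]
Since $p_\xi$ is bounded in $H^2$ uniformly in $\xi$, Minkowski's inequality shows that $V$ is bounded in $H^2$. The substitution $\xi=\delta\eta$ gives, with $p=p_{\delta\eta}(x)$,
\[
q(x,h-\delta)-q(x,h)=\frac{\delta^{1-a}}a\int_\R\chi(\delta\eta)\Big(|(\eta,\eta p)|^{-a}-|(\eta,\eta p+1)|^{-a}\Big)d\eta+O(\delta).
\]
The integrand is $O(\min\{|\eta|^{-a},|\eta|^{-1-a}\})$, and we have $|p|\ls|x-X|+\delta|\eta|$ and $\delta\le2(x-X)^2$. So as $x-X\to0$, the integral converges uniformly to $\int_\R(|\eta|^{-a}-(1+\eta^2)^{-a/2})d\eta>0$. Integration in $\delta$ yields \eqref{flux}.

\smallskip\noindent\textbf{Step 3: the contact point satisfies $X'=V(X,t)$.} Fix $t_0\in(0,T)$, and let $V_0:=V(X(t_0),t_0)$ and $Y(t):=X(t_0)+(t-t_0)V_0$. For small $\tau>0$ let $e:=\max_{|t-t_0|\le\tau}|X(t)-Y(t)|$, attained at $t_1$, and let
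\[
L(t):=\int_{Y(t)-e/2}^{Y(t)+e/2}h(x,t)\,dx .
\]
By \eqref{parab}, $L(t_0)\le\frac1{12}e^3$ and $L(t_1)\ge\frac14e^3$. By \eqref{claw}, $L'$ is the difference of the values of $V_0h-\Psi$ at the two endpoints. So \eqref{parab} and \eqref{flux} give $|L'|\le o(1)e^2$ on $[t_0-\tau,t_0+\tau]$, as $\tau\to0$. Hence $e=o(\tau)$, which is the claim.

\smallskip\noindent\textbf{Step 4: the contradiction.} For small $l>0$ let
\begin{align*}
J(l,t)&:=\int_0^l\big[h(X+\xi,t)-h(X-\xi,t)\big]d\xi,\\
\Lambda(l,t)&:=\sum_\pm h(X\pm l,t)\big[V(X\pm l,t)-V(X,t)\big].
\end{align*}
By \eqref{claw} and Steps 1--3, there is $c>0$ such that for all small $l$ and all $t\in(0,T)$,
\begin{equation}\label{J}
\p_tJ=-\sum_\pm(\Psi-X'h)(X\pm l,t)\le-\Lambda-c\,l^{4-2a}.
\end{equation}
Let $\gamma(l,t)$ be the sum of the norms of $h_{xxx}$ and $V_{xx}$ in $L^2(X-l,X+l)$. It is bounded, and for each $t$ it tends to 0 as $l\to0$. Taylor's formula gives, for $|\xi|\le l$,
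\[
h(X+\xi)=\tfrac12h_{xx}(X)\xi^2+O(\gamma l^{5/2}),\qquad V(X+\xi)-V(X)=V_x(X)\xi+O(\gamma l^{3/2}).
\]
Therefore $|J|+|\Lambda|\ls\gamma l^{7/2}$. Integrating \eqref{J} over $(0,T)$ and using dominated convergence, we obtain $l^{4-2a}=o(l^{7/2})$ as $l\to0$. This is false when $a\ge\frac14$, that is, when $\alpha\ge\frac18$. \qed

\section{Proof of Theorem \ref{T3}}\label{S6}

In this section, constants depend only on $\alpha$. Let $D^+:=(0,\infty)^2$ and $Q_r:=(0,r)^2$.

\subsection{The velocity of odd solutions}

If $\omega$ is odd in $x_1$, then \eqref{BS} becomes $u(x)=\int_{D^+}\mathcal K(x,y)\omega(y)dy$, where
\[
\mathcal K(x,y):=k(x-y)+k(x+y)-k(x-\bar y)-k(x+\bar y),\qquad k(x):=x^\perp|x|^{-2-a}.
\]
This field is tangent to both axes. Since $k$ is odd, for $x,y\in\overline{D^+}$ we have
\begin{equation}\label{Kq}
|\mathcal K(x,y)|\le4|x-y|^{-1-a},\qquad\text{and}\qquad|\mathcal K(x,y)|\le C|x||y|^{-2-a}\quad\text{if }|y|\ge2|x| .
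\end{equation}
Its second component is $\mathcal K_2(x,y)=\mathcal A(x,y)+\mathcal A(-\bar x,y)$, where
\[
\mathcal A(x,y):=(y_1-x_1)\big(|x-y|^{-2-a}-|x-\bar y|^{-2-a}\big)=-\p_{y_1}G_0(x,y).
\]
For $x,y\in D^+$ we have
\begin{equation}\label{Aq}
\begin{gathered}
\mathcal A(x,y)=-\mathcal A(y,x),\qquad\mathcal A(-\bar x,y)\ge0,\\
|\mathcal A(x,y)|\le C\min\big\{|x-y|^{-1-a},\ x_2y_2|x-y|^{-3-a}\big\}.
\end{gathered}
\end{equation}
Integrating first in $y_1$, we find
\begin{equation}\label{A1}
\int_{D^+}\mathcal A(x,y)\,dy=\int_{D^+}\mathcal A(-\bar x,y)\,dy=\frac1a\int_{-x_2}^{x_2}\frac{d\xi}{(x_1^2+\xi^2)^{a/2}}\ge2x_2|x|^{-a}.
\end{equation}
Let $U(x):=\int_{D^+}\mathcal K(x,y)dy$ be the velocity of the full quadrant, the analog of the Bahouri--Chemin flow \cite{BaCh}. From \eqref{A1} and the symmetry $U_1(x_1,x_2)=-U_2(x_2,x_1)$ we get
\begin{equation}\label{U}
U_1(x)\le-4x_1|x|^{-a}\qquad\text{and}\qquad U_2(x)\ge0 .
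\end{equation}

\subsection{Propagation of small density}

\begin{proposition}\label{wedge}
There are $\gamma,\ell\in(0,1)$, $T_*>0$, and a function $R:[0,T_*)\to(0,\ell)$ with $R(t)\to0$ as $t\to T_*$, such that the following holds. Let $\Omega_1(t)\subseteq D^+$, $t\in[0,T_*)$, be sets of area at most $16$ that are continuous in measure and satisfy \eqref{weak} with $u(x,t)=\int_{\Omega_1(t)}\mathcal K(x,y)dy$. If $\Omega_1(0)\supseteq(\gamma,3)\times(0,3)$, then for each $t\in[0,T_*)$, the set $\Omega_1(t)$ contains almost every point of
\[
\mathcal T(t):=\{x:\ R(t)<x_1<\ell,\ 0<x_2<x_1\}.
\]
\end{proposition}

\begin{proof}
By \eqref{rearr} and \eqref{Kq}, $|u|\le C_0$. Let $Z(t):=D^+\setminus\Omega_1(t)$. Since $u$ is divergence free and tangent to the axes, \eqref{weak} also holds with $Z$ in place of $\Omega_1$. By mollification, it extends to Lipschitz $\psi$ whose support in $D^+$ is bounded. We measure the density of $Z(t)$ at scale $r$ by the continuous function
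\[
I(r,t):=r^{-3}\int_{Z(t)\cap Q_r}(r-x_2)\,dx .
\]
It satisfies
\begin{equation}\label{dens}
r^2I(r,t)\le|Z(t)\cap Q_r|\le8r^2I(2r,t).
\end{equation}

The numbers $\eta,\ell\in(0,\frac1{16})$ will be chosen small in Steps 1 and 2, depending only on $\alpha$. Given them and a small $R_0\in(0,\frac\ell2)$, let
\[
\nu:=\frac\eta{12},\qquad T_*:=\frac{R_0^a}{a\nu},\qquad R(t):=(R_0^a-a\nu t)^{1/a},\qquad\gamma:=\eta R_0 ,
\]
so that $R'=-\nu R^{1-a}$. Testing with a cutoff that equals 1 on $Q_1$ and vanishes on $D^+\setminus Q_2$ gives $|Z(t)\cap Q_1|\le2\gamma+CT_*$. We fix $R_0$ so small that $C_0T_*\le\ell$ and
\begin{equation}\label{large}
I(r,t)<\eta\qquad\text{for all }r\in[\tfrac\ell2,1]\text{ and }t\in[0,T_*).
\end{equation}

We claim that $I(r,t)<\eta$ for all $t\in[0,T_*)$ and $r\in[R(t),1]$. At $t=0$ this holds because $I(r,0)\le\frac\gamma{2r}\le\frac\eta2$. In Steps 1 and 2 we consider any $t_*<T_*$ such that
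\begin{equation}\label{boot}
I(r,t)\le\eta\qquad\text{for all }t\in[0,t_*]\text{ and }r\in[R(t),1].
\end{equation}

\noindent\textbf{Step 1: the trapezoid.} By \eqref{dens} and \eqref{boot}, $|Z(t)\cap Q_r|\le8\eta r^2$ for $t\le t_*$ and $r\in[R(t),\frac12]$. We apply \eqref{rearr} on $Q_{4r}$, and sum over the shells $Q_{2^jr}\setminus Q_{2^{j-1}r}$ with $2^jr\le\frac12$. For $r\in[R(t),2\ell]$ and $x\in\overline{Q_r}$ this gives
\begin{equation}\label{small}
\int_{Z(t)\cap Q_{4r}}\frac{dy}{|x-y|^{1+a}}+r\int_{Z(t)\setminus Q_r}\frac{dy}{|y|^{2+a}}\le C\eta^{(1-a)/2}r^{1-a}+Cr\le C\delta\,r^{1-a},
\end{equation}
where $\delta:=\eta^{(1-a)/2}+\ell^a$. By \eqref{Kq}, we have $|u-U|\le C\delta r^{1-a}$ on $\overline{Q_r}$. Take $r=x_1$ and use \eqref{U}. If $\delta$ is small, we obtain
\begin{equation}\label{signs}
u_1(x,t)\le-x_1^{1-a}\le u_2(x,t)\qquad\text{when }R(t)\le x_1\le2\ell\text{ and }0<x_2\le x_1 .
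\end{equation}
Now let
\[
\psi(x,t):=\big(\min\{x_1-R(t),\ x_1-x_2,\ 2\ell-C_0t-x_1\}\big)_+ .
\]
Almost everywhere on $\{\psi>0\}$, the quantity $\p_t\psi+u\cdot\nabla\psi$ equals $u_1-R'$, or $u_1-u_2$, or $-C_0-u_1$. All three are non-positive, by \eqref{signs} and $|u|\le C_0$. Since $\int_{Z(0)}\psi\,dx=0$, we get $\int_{Z(t)}\psi\,dx=0$. Thus
\begin{equation}\label{empty}
|Z(t)\cap\mathcal T(t)|=0\qquad\text{for }t\in[0,t_*].
\end{equation}

\noindent\textbf{Step 2: the set $Z$ moves up on average.} Let $t\le t_*$ and $r\in[R(t),\frac\ell2]$, and write $E:=Z(t)\cap Q_r$ and $E':=Z(t)\setminus Q_r$. We first show that
\begin{equation}\label{outer}
\int_{E'}|\mathcal A(x,y)|\,dy\le C\delta\,x_2r^{-a}\qquad\text{for }x\in Q_r .
\end{equation}
By \eqref{Aq}, $|\mathcal A(x,y)|\le Cx_2|y|^{-2-a}$ whenever $|x-y|\ge\frac r2$. If $x_2\ge\frac r2$, we use this bound outside $Q_{4r}$ and the bound $C|x-y|^{-1-a}$ inside, so \eqref{outer} follows from \eqref{small}. If $x_2<\frac r2$, we use \eqref{empty}, which shows that almost every $y\in E'$ has $y_2\ge r$ or $y_1\ge\ell\ge2r$. Then $|x-y|\ge\frac r2$, and \eqref{outer} again follows from \eqref{small}.

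Since $\mathcal A(-\bar x,y)\ge0$, we have
\[
u_2(x,t)\ge\int_{D^+}\mathcal A(x,y)\,dy-\int_E\mathcal A(x,y)\,dy-\int_{E'}\mathcal A(x,y)\,dy .
\]
Integrate this over $x\in E$. The middle term vanishes because $\mathcal A$ is antisymmetric. The first term is at least $\sqrt2\,x_2r^{-a}$ by \eqref{A1}. So if $\delta$ is small, which fixes $\eta$ and $\ell$, then
\begin{equation}\label{up}
\int_Eu_2\,dx\ge r^{-a}\int_Ex_2\,dx\ge r^{-a}\,\frac{|E|^2}{2r}\ge\frac12\,r^{3-a}I(r,t)^2 .
\end{equation}
The second inequality holds because among subsets of $Q_r$ with given area, $\int_Ex_2dx$ is smallest for a horizontal strip at the bottom.

\smallskip\noindent\textbf{Step 3: proof of the claim.} If the claim fails, there is a first time $t_*\in(0,T_*)$ at which $I(r_*,t_*)=\eta$ for some $r_*\in[R(t_*),1]$. Then \eqref{boot} holds, and $r_*<\frac\ell2$ by \eqref{large}. Let $r(t):=r_*+R(t)-R(t_*)$. For $t\le t_*$ close to $t_*$ we have
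\[
R(t)\le r(t)\le\tfrac\ell2,\qquad-\nu r^{1-a}\le r'<0,\qquad I(t):=I(r(t),t)>\tfrac\eta2 .
\]
We test with $\psi:=r(t)^{-3}(r(t)-x_2)_+\chi(x_1)$, where $\chi$ is smooth, $\chi=1$ on $[0,\frac\ell2]$, and $\chi=0$ on $[\ell,\infty)$. By \eqref{empty}, only $E=Z(t)\cap Q_{r(t)}$ contributes. So for almost all such $t$, \eqref{up} gives
\[
I'=-\frac{3r'}rI+r^{-3}\int_E(r'-u_2)\,dx\le r^{-a}I\Big(3\nu-\frac I2\Big)<0 .
\]
Thus $I(t)>\eta$ for $t$ slightly less than $t_*$, contradicting \eqref{boot}. The claim follows, and then \eqref{empty} holds for every $t_*<T_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\Omega_1(0)$ be a simply connected domain with $C^\infty$ boundary such that
\[
(\gamma,3)\times(0,3)\subseteq\Omega_1(0)\subseteq(\tfrac\gamma2,4)\times(0,4).
\]
We require that its boundary meet $\p D$ in one segment, and leave $\p D$ at each endpoint $(c,0)$ along the graph of $e^{-1/|x_1-c|}$. Let $\Omega_2(0)$ be the reflection of $\Omega_1(0)$ across the $x_2$-axis. Then $E_\beta(\Omega(0))<\infty$ for all $\beta<2$.

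By uniqueness, the solution from Theorem \ref{T1} is odd in $x_1$. Its two boundaries are disjoint, so they do not meet the $x_2$-axis, and $\Omega_1(t)\subseteq D^+$. It conserves area and satisfies \eqref{weak}. If $T_\omega>T_*$, Proposition \ref{wedge} shows that the distance of $\p\Omega_1(t)$ and $\p\Omega_2(t)$ is at most $2R(t)$, which tends to 0 as $t\to T_*$. This contradicts the boundedness of $F(\Omega(t))$ on $[0,T_*]$. Hence $T_\omega\le T_*$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BaCh} H. Bahouri and J.-Y. Chemin, {\it \'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides}, Arch. Rational Mech. Anal. {\bf 127} (1994), 159--181.

\bibitem{BBD} E. Beretta, M. Bertsch, and R. Dal Passo, {\it Nonnegative solutions of a fourth-order nonlinear degenerate parabolic equation}, Arch. Rational Mech. Anal. {\bf 129} (1995), 175--200.

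\bibitem{BeCo} A. Bertozzi and P. Constantin, {\it Global regularity for vortex patches}, Comm. Math. Phys. {\bf 152} (1993), 19--28.

\bibitem{BP} A. Bertozzi and M. Pugh, {\it The lubrication approximation for thin viscous films: regularity and long time behavior of weak solutions}, Comm. Pure Appl. Math. {\bf 49} (1996), 85--123.

\bibitem{Br} A. Bressan, {\it The unique limit of the Glimm scheme}, Arch. Rational Mech. Anal. {\bf 130} (1995), 205--230.

\bibitem{Ch} J.-Y. Chemin, {\it Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels}, Ann. Sci. \'Ecole Norm. Sup. {\bf 26} (1993), 517--542.

\bibitem{CS} S. Chen and Y. Sun, {\it On SQG patches with $H^2$ regularity}, arXiv:2611.31923.

\bibitem{CMT} P. Constantin, A. Majda, and E. Tabak, {\it Formation of strong fronts in the 2D quasi-geostrophic thermal active scalar}, Nonlinearity {\bf 7} (1994), 1495--1533.

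\bibitem{CFMR} D. C\'ordoba, M.A. Fontelos, A.M. Mancho, and J.L. Rodrigo, {\it Evidence of singularities for a family of contour dynamics equations}, Proc. Natl. Acad. Sci. USA {\bf 102} (2005), 5949--5952.

\bibitem{G} F. Gancedo, {\it Existence for the $\alpha$-patch model and the QG sharp front in Sobolev spaces}, Adv. Math. {\bf 217} (2008), 2569--2598.

\bibitem{GP} F. Gancedo and N. Patel, {\it On the local existence and blow-up for generalized SQG patches}, Ann. PDE {\bf 7} (2021), Paper No. 4.

\bibitem{GSP} J. G\'omez-Serrano and M. Pasquariello, {\it Self-similar solutions for the gSQG patch equations}, arXiv:2610.32857.

\bibitem{ISG} D. Iftimie, T. Sideris, and P. Gamblin, {\it On the evolution of compactly supported planar vorticity}, Comm. Partial Differential Equations {\bf 24} (1999), 1709--1730.

\bibitem{JZ} J. Jeon and A. Zlato\v s, {\it Well-posedness and finite time singularity for touching g-SQG patches on the plane}, arXiv:2509.01687.

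\bibitem{KL} A. Kiselev and X. Luo, {\it The $\alpha$-SQG patch problem is illposed in $C^{2,\beta}$ and $W^{2,p}$}, arXiv:2306.04193.

\bibitem{KRYZ} A. Kiselev, L. Ryzhik, Y. Yao, and A. Zlato\v s, {\it Finite time singularity for the modified SQG patch equation}, Ann. of Math. {\bf 184} (2016), 909--948.

\bibitem{KYZ} A. Kiselev, Y. Yao, and A. Zlato\v s, {\it Local regularity for the modified SQG patch equation}, Comm. Pure Appl. Math. {\bf 70} (2017), 1253--1315. Statement numbers refer to arXiv:1508.07611.

\bibitem{MTXX} Q. Miao, C. Tan, L. Xue, and Z. Xue, {\it Local regularity and finite-time singularity for a class of generalized SQG patches on the half-plane}, arXiv:2410.19273.

\bibitem{Ro} J.L. Rodrigo, {\it On the evolution of sharp fronts for the quasi-geostrophic equation}, Comm. Pure Appl. Math. {\bf 58} (2005), 821--866.

\bibitem{Z} A. Zlato\v s, {\it Local regularity and finite time singularity for the generalized SQG equation on the half-plane}, arXiv:2305.02427.

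\end{thebibliography}
\end{document}
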